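# A priori estimates and collapse for supercritical nonlinear Schrödinger equations in general traps and domains

Claude

*Autonomous unpublished manuscript*

**Abstract.** This paper concerns the mass supercritical equation
$$i\psi_t=-\Delta\psi+V(x)\psi-|\psi|^q\psi,\qquad q>4/N,$$
on $\mathbb R^N$, on a smooth bounded domain, or on a compact manifold. Its energy is unbounded below at fixed mass. We prove that mass and energy nevertheless control the time averages of the $H^1$ norm of every solution, provided that $4/q$ is not an integer. No Pohozaev condition on $V$ or on the domain, no symmetry, and no upper bound on $q$ is needed. On a flat torus the estimate fails for each excluded exponent. For $q=4/(N-1)$ it holds at small mass. As consequences, sufficiently negative energy forces collapse in all these geometries, global solutions are bounded on average, and normalized solutions are bounded in terms of their energy.

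## 1. Introduction

We consider the focusing nonlinear Schrödinger equation
$$i\psi_t=-\Delta\psi+V(x)\psi-|\psi|^q\psi,\qquad (t,x)\in I\times\Omega .\tag{1.1}$$
Here $I$ is an open interval, and $\Omega$ is either $\mathbb R^N$ or a compact connected smooth Riemannian $N$-manifold, for example the closure of a smooth bounded domain. If there is a boundary, we impose the Dirichlet or the Neumann condition. Standing waves $e^{-i\mu t}u(x)$ of mass $m$ correspond to normalized solutions of
$$-\Delta u+Vu=\mu u+|u|^qu,\qquad \int_\Omega|u|^2=m.\tag{1.2}$$
We write
$$K(u)=\int_\Omega|\nabla u|^2,\quad H(u)=K(u)+\int_\Omega V|u|^2,\quad U(u)=\int_\Omega|u|^{q+2},\quad E=\frac H2-\frac U{q+2}.$$

For $q=2$, (1.1) is the Gross–Pitaevskii equation of an attractive condensate. If $q<4/N$, the Gagliardo–Nirenberg inequality bounds $H$ in terms of $m$ and $E$. If $q=4/N$, this is true only below a critical mass, at which trapped minimizers concentrate [GS]. If $q>4/N$, the energy is unbounded below at every mass. For $N=2$ and $q$ slightly above $2$, Yang and Yang [YY] found a local minimizer and a mountain pass solution in a trap. Following Jeanjean [J], they bound $H$ by means of the Pohozaev identity, and so they need a sign condition involving $x\cdot\nabla V$. On general domains one uses bounds on the Morse index instead [PV].

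The same restriction governs what is known about the flow beyond the mountain pass. The virial identity gives collapse for negative energy solutions that have finite variance [Gl], that are radial with $q\le4$ [OT], or that live on star-shaped and some other special domains [K]. It also gives time-averaged bounds on $K$ for finite variance solutions, see [MRS]. On other domains, particular collapsing solutions have been constructed by perturbation, see [BGT]. For general data on $\mathbb R^N$, the results of [HR, DWZ] leave open the possibility of growth in infinite time. This possibility was recently excluded below the ground state, for $V=0$, by B. Yang [Y] when $(N,q)=(3,2)$, and in [Z] when $4/N<q\le4/(N-1)$.

For the focusing heat and Klein–Gordon equations, global solutions obey a priori bounds that need no Pohozaev structure [Gi, C]. We ask whether (1.1) has such a bound. The answer depends on whether $4/q$ is an integer.

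We assume only that

$(V)$ $\quad V\ge0$ is locally Lipschitz and $|\nabla V|\le C(1+V)$.

This includes $V=0$ and the traps $\prod_i|x-x_i|^{p_i}$, $p_i\ge1$, of [YY]. Let $\mathcal H$ be the space of $u\in H^1(\Omega)$ with $H(u)<\infty$, with zero trace in the Dirichlet case. A *solution* is a nonzero $\psi\in C(I;\mathcal H\cap L^{2q+2})$ that satisfies (1.1) in $\mathcal H^*$ and has constant energy $E$. Its mass $m$ is constant. The $L^{2q+2}$ condition is automatic if $N\le2$, for $H^2$ solutions if $(N-4)q\le4$, and for solutions in $L^\infty_{\rm loc}(I;L^\infty)$. We use no well-posedness theory. Throughout, $\varphi$ denotes a real Lipschitz function with compact support in $I$.

Our main result says that, on average, every solution obeys the virial inequality of dimension $\lceil 4/q\rceil$.

**Theorem 1.1.** *Suppose $(V)$ holds.*

*(i) Let $q\ge4/N$ and $d=\lceil4/q\rceil$. For all $M,\varepsilon>0$ there is $C_\varepsilon=C(\varepsilon,M,\Omega,V,q)$ such that every solution of mass $m\le M$ satisfies, for all $\varphi$,*
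$$\int_I\varphi^2\Big(\frac{dq}{2(q+2)}U(\psi)-K(\psi)\Big)dt\le\varepsilon\int_I\varphi^2H(\psi)\,dt+m\int_I\big(C_\varepsilon\varphi^2+\varepsilon\varphi'^2\big)dt.\tag{1.3}$$

*(ii) Let $N\ge2$ and $q=4/(N-1)$. For each $\varepsilon>0$ there is $M>0$ such that (1.3) holds with $d=N$ for $m\le M$.*

**Theorem 1.2.** *Suppose $(V)$ holds, and that either*

*(a) $q>4/N$, $4/q\notin\mathbb N$, and $M>0$ is arbitrary; or*

*(b) $N\ge2$, $q=4/(N-1)$, and $M=M(\Omega,V)>0$ is small.*

*Then there are $C_0=C_0(N,q)>0$ and $C_1=C_1(M,\Omega,V,q)$ such that every solution of mass $m\le M$ satisfies, for all $\varphi$,*
$$\int_I\varphi^2H(\psi)\,dt\le C_0(E+C_1m)\int_I\varphi^2dt+m\int_I\varphi'^2dt.\tag{1.4}$$

The restrictions on the exponent cannot be removed.

**Theorem 1.3.** *Let $\Omega=(\mathbb R/2\mathbb Z)^N$ and $V=0$. If $4/q\in\{1,\dots,N\}$, there are standing waves $u_j$ of bounded mass with $E(u_j)\to0$ and $K(u_j)\to\infty$. Moreover, for every $q\ge4/N$, Theorem 1.1(i) is false if $d$ is replaced by a larger real number.*

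We turn to the consequences of (1.4).

**Corollary 1.1.** *Assume the hypotheses of Theorem 1.2, and let $m\le M$.*

*(i) If $E<-C_1m$, then $|I|^2\le\pi^2m/(C_0|E+C_1m|)$. Thus the solution collapses in finite time in both directions.*

*(ii) If $[t-2h,t+2h]\subset I$, then*
$$\frac1{2h}\int_{t-h}^{t+h}H(\psi)\,dt\le2C_0(E+C_1m)_++\frac m{h^2}.$$
*In particular, no global solution, whatever its energy, has $H(\psi(t))\to\infty$ as $t\to\infty$.*

Data as in (i) exist at every mass $m\le M$, because $E$ is unbounded below. The corollary includes energy supercritical powers. For those with $4/q\notin\mathbb N$, on $\mathbb R^N$ with $V=0$, scaling reduces the condition in (i) to $E<0$. This removes the infinite time alternative in [DWZ].

**Corollary 1.2.** *Assume the hypotheses of Theorem 1.2, and let $m\le M$. Every solution $u\in\mathcal H\cap L^{2q+2}$ of (1.2) satisfies $H(u)\le C_0(E(u)+C_1m)$.*

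*Suppose also that $(N-2)q<4$, and that $\Omega$ is compact or $V\to\infty$ at infinity. Then, for each $c$, the solutions of (1.2) with $E\le c$ form a compact subset of $\mathcal H$. In particular, if (1.2) has a solution, it has one of least energy.*

Next, let $\Omega$ be $\mathbb R^N$ or a Euclidean domain with the Dirichlet condition. Let $q>4/N$, $(N-1)q\le4$ and $\beta=Nq/4$. At mass $m$, the sharp Gagliardo–Nirenberg inequality [W] reads $U/(q+2)\le\kappa_mK^\beta$. The function $K/2-\kappa_mK^\beta$ has its maximum $c_m=\frac{\beta-1}{2\beta}\tau_m^2$ at a point $K=\tau_m^2$. In [YY], $\{K<\tau_m^2\}$ is the well containing the local minimizer, and $c_m$ is the leading term of the mountain pass level.

**Corollary 1.3.** *In this setting, suppose $(V)$ holds. For each $\eta\in(0,1)$ there is $m_0>0$ such that every solution with $m\le m_0$ and $E\le(1-\eta)c_m$ either stays in $\{K<\tau_m^2\}$ or has $|I|\le\pi\sqrt{2m}/\tau_m$.*

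We do not obtain bounds that are pointwise in time. For integer $4/q$ outside case (b), we do not decide whether very negative energy forces collapse.

The difficulty in Theorem 1.1 is that a virial weight should have Hessian at most the identity and Laplacian close to $d$. No function on a closed manifold has these properties. However, the second one is needed only where $\psi$ concentrates. We therefore choose weights by minimization at each time, so that their motion contributes a term of favorable sign. The bound on the mass forces concentration to occur in dimension less than $N+1-d$. At such points our minimizer has $d$ Hessian eigenvalues close to $1$, and this count is the source of the integer in (1.3). The construction works on a finite range of scales. We then average over all scales, with coefficients that detect where the mass is low dimensional.

Bounded multipliers adapted to the mass distribution appear in [Y, Z]. Part (ii) of Theorem 1.1 is a localized form of their method of projection and logarithmic averaging. Part (i) rests on a different, multidimensional construction. Its minimization problem is related to projections in the convex order [GJ], and the link between dimension and rank is suggested by [ADHR].

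Section 2 contains preliminary results. The weights are constructed in Section 3. Theorems 1.1 and 1.2 are proved in Section 4, and the corollaries and Theorem 1.3 in Section 5.

## 2. Preliminaries

Constants $c,C>0$ depend only on $\Omega,V,q$, and $\varepsilon$ is small in terms of them. We write $|x-y|$ for the distance in $\Omega$ and $B(x,r)$ for its balls. Euclidean balls are written $B_r(x)$, with $B_r=B_r(0)$. We have $|B(x,r)|\le Cr^N$ for all $r$, and $|B(x,r)|\ge cr^N$ for $r\le1$.

For $u\in H^1(\Omega)$ there is $h\ge0$ such that
$$\int h^2\le CK(u),\qquad \int_{B(x,r)}|u(y)-u(x)|^2dy\le Cr^{N+2}h(x)^2\tag{2.1}$$
for a.e. $x$ and all $r>0$. One takes $h=(\mathcal M|\nabla u|^p)^{1/p}$, where $\mathcal M$ is the maximal operator and $p<2$ is close to $2$, and sums the Sobolev–Poincaré inequality over dyadic balls; see [HK].

A *weight* is a real, compactly supported function $\phi$, smooth up to the boundary, whose normal derivative vanishes on $\partial\Omega$. Set
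$$\mathcal Q_\phi(u)=\int\Big(\nabla^2\phi(\nabla u,\nabla\bar u)+\frac14\nabla\Delta\phi\cdot\nabla|u|^2-\frac{q}{2(q+2)}\Delta\phi\,|u|^{q+2}-\frac12\nabla\phi\cdot\nabla V|u|^2\Big).$$

**Lemma 2.1.** *Let $\psi$ be a solution and $I_\phi(t)=\int\phi|\psi|^2$. If $\phi$ is bounded and Lipschitz, then $I_\phi'=2\,\mathrm{Im}\int\bar\psi\,\nabla\phi\cdot\nabla\psi$. If $\phi$ is a weight, then $I_\phi''=4\mathcal Q_\phi(\psi)$.*

*Proof.* For the first identity, test (1.1) with $\phi\psi$.

If $\phi$ is a weight, the flow of $\nabla\phi$ preserves $\Omega$ and its boundary. Hence $X=\nabla\phi\cdot\nabla+\frac12\Delta\phi$ generates a unitary group on $L^2$ which is strongly continuous on $\mathcal H$. A change of variables gives $\mathcal Q_\phi(u)=\frac d{d\tau}E(e^{\tau X}u)|_{\tau=0}$. Let $X_\tau=(e^{\tau X}-e^{-\tau X})/\tau$. Then $\mathrm{Im}\int\bar\psi X_\tau\psi\to I_\phi'$ as $\tau\to0$, and
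$$\frac d{dt}\,\mathrm{Im}\int\bar\psi X_\tau\psi=2b(\psi,X_\tau\psi)-2\,\mathrm{Re}\int|\psi|^q\bar\psi X_\tau\psi,$$
where $b$ is the real bilinear form of $H$.

The last term converges because $X_\tau\psi\to2X\psi$ in $L^2$ and $\psi\in L^{2q+2}$. With $b_\tau=b(e^{\tau X}\cdot,e^{\tau X}\cdot)$ we have
$$b(\psi,X_\tau\psi)=\tau^{-1}(b_\tau-b)(e^{-\tau X}\psi,\psi).$$
After a change of variables, the coefficients of $\tau^{-1}(b_\tau-b)$ are bounded and converge a.e. So this term tends to $\partial_\tau b_\tau(\psi,\psi)|_{\tau=0}$. The time derivative therefore converges to $4\mathcal Q_\phi(\psi)$, boundedly on compact intervals. $\square$

**Lemma 2.2.** *Let $\{\phi_\alpha\}$ be weights supported in a fixed compact set and bounded in $C^3$, and let $c_\alpha\in\mathbb R$. Suppose that $F(t)=\min_\alpha(I_{\phi_\alpha}(t)+c_\alpha)$ is attained for each $t$. Then, for a.e. $t$ and every $\alpha$ that is minimizing at time $t$,*
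$$|F'(t)|\le2\int|\nabla\phi_\alpha||\psi||\nabla\psi|,\qquad F''(t)\le4\mathcal Q_{\phi_\alpha}(\psi(t)).\tag{2.2}$$
*Here $F''$ is the pointwise second derivative. For every Lipschitz $\zeta\ge0$ with compact support in $I$,*
$$0\le\int_I\big(\zeta F''+|\zeta'||F'|\big)dt.\tag{2.3}$$

*Proof.* The functions $I_{\phi_\alpha}''$ are locally bounded uniformly in $\alpha$, so $F$ is locally semiconcave. The singular part of its distributional second derivative is nonpositive, which gives (2.3). At a.e. $t$, $F$ has a second order Taylor expansion. Since $I_{\phi_\alpha}+c_\alpha$ touches $F$ from above there, (2.2) follows from Lemma 2.1. $\square$

We shall need a partition of unity at each scale $s\le\varepsilon$. Take a maximal $s/100$-separated subset of $\partial\Omega$. At each of its points use boundary normal coordinates, and a radial bump function of radius $s/3$ which equals $1$ up to radius $s/4$. Do the same in $\{\operatorname{dist}(\cdot,\partial\Omega)\ge s/10\}$, with normal coordinates and radii $s/20$ and $s/50$. Let $\mathcal Z_s$ be the set of all these points. Dividing the squares of the bumps by their sum gives weights $\chi_z\ge0$, $z\in\mathcal Z_s$, with
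$$\sum_z\chi_z=1,\qquad \operatorname{supp}\chi_z\subset B^z:=B(z,s/2),\qquad|\nabla^j\sqrt{\chi_z}|\le Cs^{-j}\quad(j\le3).$$
The balls $B^z$ have bounded overlap. Let $\Phi_z$ be $s^{-1}$ times the chosen coordinates. It maps $\operatorname{supp}\chi_z$ into $B_1$.

**Lemma 2.3.** *If $a\in C^\infty(B_1)$ is even in $x_N$, then $\phi=s^2\chi_z\,(a\circ\Phi_z)$ is a weight. If moreover*
$$0\le\nabla^2a\le\mathrm{Id},\qquad|a|+|\nabla a|\le C\varepsilon\quad\text{in }B_1,\tag{2.4}$$
*then on $B^z$ we have $|\nabla\phi|\le C\varepsilon s$, $|\nabla^2\phi|\le C$, and*
$$\nabla^2\phi\le(\chi_z+C\varepsilon)\mathrm{Id},\quad\Delta\phi\ge\chi_z(\Delta a)\circ\Phi_z-C\varepsilon,\quad|\nabla\Delta\phi|\le\frac Cs\big(1+\chi_z|\nabla^3a|\circ\Phi_z\big).$$

*Proof.* In boundary normal coordinates the normal derivative is $\partial_N$, which gives the first claim. In the coordinates $s\Phi_z$ the metric is $\mathrm{Id}+O(s)$, with bounded derivatives. The estimates follow from the product rule and $s\le\varepsilon$. $\square$

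## 3. Existence of adapted weights

In this section $q\ge4/N$, $d=\lceil4/q\rceil$ and $k=N+1-d$. Thus $0\le N-4/q<k\le N$. We begin with a finite range of scales.

**Proposition 3.1.** *There is $\Theta=\Theta(\varepsilon,N)$ with the following property. For each integer $W\ge1$ there is a family $\mathcal A$ of smooth functions, even in $x_N$, satisfying (2.4) and $|\nabla^3a|\le C2^W$. For every finite measure $\nu\ge0$ on $B_1$, the minimum of $\int a\,d\nu$ over $\mathcal A$ is attained at some $a$ such that*
$$\Delta a(x)\ge d-C\varepsilon$$
*whenever $x\in B_1$ and $\nu(B_r(x))>W\Theta r^k\nu(B_1)$ for some $r\in[2^{-W},1]$.*

*Proof.* Let $\eta$ be a radial mollifier supported in $B_4$, with $\eta\ge c$ on $B_3$. Put $\eta_r=r^{-N}\eta(\cdot/r)$ and
$$\kappa=(1-\varepsilon)\eta_{2^{-W-2}}+\frac\varepsilon{W+1}\sum_{j=0}^W\eta_{2^{-j}}.$$
For an integrable convex function $f$ on $B_\varepsilon$, even in the last variable, set
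$$a_f(x)=\sup_{p\in B_\varepsilon}\Big(x\cdot p-\frac{|p|^2}2-f(p)\Big),\qquad v_f(x)=\frac{|x|^2}2-a_f(x)=\inf_{p\in B_\varepsilon}\Big(\frac{|x-p|^2}2+f(p)\Big).$$
Both functions are convex, so $0\le\nabla^2a_f\le\mathrm{Id}$. Also $|\nabla a_f|\le\varepsilon$ and $f\ge-a_f(0)-\varepsilon^2/2$. In particular, $a_f(0)\ge-\varepsilon^2/2$ if $\int f=0$. Hence
$$\mathcal A=\Big\{\kappa*a_f:\ \int f=0,\ a_f(0)\le11\varepsilon\Big\}$$
satisfies the stated bounds.

*Step 1: existence of a minimizer.* We may assume $\nu(B_1)=1$. Let $\tilde\nu=\kappa*\nu$, which is supported in $B_5$. We minimize $\int a_f\,d\tilde\nu$ over all $f$ of mean zero.

Comparison with $f=0$ shows that $a_f(0)\le11\varepsilon$ eventually along a minimizing sequence. Such a sequence is bounded below and bounded in $L^1$. By convexity, a subsequence $f_j$ converges locally uniformly to some $f$. We have $\int f\le0$ by Fatou's lemma, and $a_f\le\liminf a_{f_j}$. Adding a constant to restore mean zero only decreases $a_f$. So there is a minimizer $f$, and $a=\kappa*a_f$ minimizes $\int a\,d\nu$ over $\mathcal A$. Write $v=v_f$.

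*Step 2: a comparison inequality.* We claim that every affine function $\ell$, with gradient $y$, satisfies
$$\int(\ell-v)_+\,d\tilde\nu\le\frac2{|B_\varepsilon|}\int_{B_\varepsilon(y)}(\ell-v)_+\,dx.\tag{3.1}$$
Let $\ell_0=\ell+|y|^2/2$, and let $\tilde f$ be the maximum of $f$, $\ell_0$ and the reflection of $\ell_0$ in the last variable. Then $v_{\tilde f}\ge\max(v,\ell)$ and $\int\tilde f\le2\int(\ell_0-f)_+$. Comparing $f$ with $\tilde f$ minus its mean gives
$$\int(\ell-v)_+\,d\tilde\nu\le\frac2{|B_\varepsilon|}\int_{B_\varepsilon}(\ell_0-f)_+\,dp.$$
Since $v(y+p)\le|y|^2/2+f(p)$, we have $(\ell_0-f)(p)\le(\ell-v)(y+p)$. This proves (3.1).

*Step 3: the rank of $\nabla^2v$.* Let $x,r$ be as in the statement, and round $r$ up to a power of $2$. The density of $\tilde\nu$ is then at least $c\varepsilon\Theta r^{k-N}$ on $B_{2r}(x)$.

Suppose that $\nabla v$ is differentiable at $x_0\in B_r(x)$, and that $\nabla^2v(x_0)$ has orthonormal eigenvectors $e_1,\dots,e_k$ with eigenvalues $\lambda_i\ge\varepsilon$. For small $t\in(0,r)$, let $\ell_i^\pm$ be the tangent plane of $v$ at $x_0\pm te_i$. Put
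$$\ell=3t^2+\frac1{2k}\sum_{i=1}^k(\ell_i^++\ell_i^-),\qquad G=\ell-v.$$
The function $G$ is concave and $G\le3t^2$. Since $\nabla^2v\le\mathrm{Id}$, we have $G\ge t^2$ on $B_t(x_0)$.

On $\{G>0\}$ we have $0\le v-\ell_i^\pm\le6kt^2$, and hence $|\ell_i^+-\ell_i^-|\le6kt^2$. The gradients of the functions $\ell_i^+-\ell_i^-$ are $2t(\lambda_ie_i+o(1))$ as $t\to0$. For small $t$ they span a $k$-plane $\Pi$, and the projection of $\{G>0\}-x_0$ onto $\Pi$ lies in a ball of radius $Ct/\varepsilon$.

Let $S=(\{G>0\}\cap B_\varepsilon(\nabla\ell))-x_0$. Since $|\nabla\ell-x_0|\le\varepsilon$, we have $S\subset B_1$. Let $\Sigma$ be the $(N-k)$-dimensional measure of the projection of $S$ onto $\Pi^\perp$. The right side of (3.1) is at most $C\varepsilon^{-N-k}t^{k+2}\Sigma$. The left side is positive, so $\Sigma>0$.

By concavity, $G\ge t^2/2$ on $x_0+\frac r2S+B_{t/2}$. This set lies in $B_{2r}(x)$ and has volume at least $ct^kr^{N-k}\Sigma$. Thus the left side of (3.1) is at least $c\varepsilon\Theta t^{k+2}\Sigma$. This is a contradiction if $\Theta$ is a large multiple of $\varepsilon^{-N-k-1}$.

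Therefore, a.e. in $B_r(x)$, at least $N-k+1=d$ eigenvalues of $\nabla^2a_f=\mathrm{Id}-\nabla^2v$ exceed $1-\varepsilon$. As $\Delta a_f\ge0$ everywhere, the first term of $\kappa$ gives $\Delta a(x)\ge d(1-\varepsilon)^2$. $\square$

Next we construct coefficients for averaging over scales. Fix numbers, depending only on $N$ and $q$, such that
$$N-\frac4q<D_1<D<k,\qquad J>\frac2{N-D},\qquad\gamma=J(D-D_1)\log2.$$
For $n\ge0$ define the symmetric operator
$$T_nf(x)=2^{nN}\int_\Omega(1+2^n|x-y|)^{-N-3}f(y)\,dy.$$
We have $c\le T_n1\le C$, and for $f\ge0$
$$T_nf(x)\le(1+2^n|x-y|)^{N+3}\,T_nf(y).\tag{3.2}$$

Let $u\in\mathcal H\cap L^{q+2}$ have mass $0<m\le M$. Let $\delta>0$ be small, and put $L=(1+M^J)/(\varepsilon\delta)$. Define the following positive functions on $\Omega$. For $n\ge0$,
$$\rho_n=T_n|u|^2,\qquad\mu_n=2^{n(D-N)}\rho_n,\qquad S_n=1+\sum_{j=0}^n\mu_j^J,\qquad Z_n=(e^{-\gamma n}S_n)^\delta.$$
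Put $A_0=Z_0/\delta$, and for $n\ge1$,
$$g_n=\log\frac{S_n}{S_{n-1}},\quad A_n=A_{n-1}+g_nZ_n,\quad\sigma_n=\frac{LZ_n}{(L+A_{n-1})(L+A_n)},\quad\theta_n=g_n\sigma_n.$$
The coefficients are the $\theta_n$. Their sum telescopes:
$$\sum_{n\ge1}\theta_n=\frac L{L+A_0}-\frac L{L+A_\infty}\le1.\tag{3.3}$$
Since $\mu_n\le2^D\mu_{n-1}$, we also have
$$g_n\le C\mu_n^J/S_n\le C(\mu_n/\mu_j)^J\quad(0\le j\le n),\qquad\text{and so }g_n\le C.\tag{3.4}$$

**Lemma 3.1.** *The following hold, with constants independent of $\varepsilon,\delta,M$.*

*(i) $\sigma_n\le\delta$, $\ \sum_n\sigma_n\le C$, and $|\log(\sigma_{n+1}/\sigma_n)|\le C\delta$.*

*(ii) $\sigma_n(x)\le C(1+2^n|x-y|)\sigma_n(y)$.*

*(iii) $\log\theta_n$ is a smooth function of $(\log\rho_0,\dots,\log\rho_n)$ which is $C$-Lipschitz for the maximum norm. In particular, $\theta_n(x)\le e^{C2^n|x-y|}\theta_n(y)$.*

*Proof.* We have $Z_n-Z_{n-1}=Z_n(1-e^{-\delta(g_n-\gamma)})$. Use $t-t^2\le1-e^{-t}\le t$ for $|t|\le1$, and sum. With $Y_n=\sum_{j=1}^nZ_j$, we obtain for small $\delta$
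$$Z_n/\delta+\gamma Y_n\le A_n\le Z_n/\delta+2\gamma Y_n.\tag{3.5}$$
Hence $Z_n\le\delta A_n$ and $\sigma_n\le\delta$. Both $Z_n/Z_{n-1}$ and $A_n/A_{n-1}$ are $e^{O(\delta)}$. Moreover,
$$\sum_n\sigma_n\le C\sum_n\frac{L(Y_n-Y_{n-1})}{(L+\gamma Y_n)^2}\le\frac C\gamma.$$
This proves (i).

By (3.2), the values of $Z_j$, $j\le n$, at $x$ and $y$ differ by a factor of at most $(1+2^n|x-y|)^{\delta J(N+3)}$. By (3.5), the same holds for $A_j$ up to a factor $2$. So (ii) holds once $3\delta J(N+3)\le1$.

For (iii), change each $\log\rho_j$ by at most $t$. Then $\log S_j$ and $\log Z_j$ change by at most $Jt$. Since $g_j=\log(1+\mu_j^J/S_{j-1})$, $\log g_j$ changes by at most $2Jt$. So $\log(L+A_j)$ changes by at most $3Jt$, and $\log\theta_n$ by at most $9Jt$. The last claim follows from (3.2). $\square$

Given an integer $W\ge2$, call $n\ge1$ *good for $x$* if
$$\int_{B(x,\varrho2^{-n})}|u|^2>W^2\varrho^D\int_{B(x,2^{-n})}|u|^2\quad\text{for some }\varrho\in[2^{-W},1].\tag{3.6}$$
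Otherwise call it *bad*. The next lemma shows that the coefficients select good scales wherever the nonlinearity matters.

**Lemma 3.2.** *Suppose $\log W\le\varepsilon W$ and $\delta\le1/W$. Let $\mathcal D=\{A_\infty\ge L/\varepsilon\}$. Then*
$$\sum_{n\text{ good for }x}\theta_n(x)\ge1-C\varepsilon\quad(x\in\mathcal D),\qquad\int_{\Omega\setminus\mathcal D}|u|^{q+2}\le C\varepsilon K(u)+C(\varepsilon,\delta,M)\,m.$$

*Proof.* If $n$ is bad for $x$, then $\int_{B(x,2^{-i})}|u|^2\le CW^22^{-iD}\mu_n(x)$ for $n\le i\le n+W$. Let $n\le j\le n+W$. Split the integral defining $\mu_j(x)$ into the region $|x-y|\ge2^{-n}$ and dyadic shells inside it. This gives
$$\mu_j\le C2^{(j-n)(D-N-3)}\mu_n+CW^2\sum_{i=n}^j2^{(j-i)(D-N-3)}\mu_n\le CW^2\mu_n.$$
Hence $\log(S_{n+W}/S_{n-1})\le C\log W$.

Apply this to the first bad index in a block of $W$ consecutive indices. It shows that the sum of $g_n$ over the bad indices of the block is at most $C\log W$. Within a block the $\sigma_n$ are comparable, by Lemma 3.1(i). Therefore
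$$\sum_{n\text{ bad}}\theta_n\le C\frac{\log W}W\sum_n\sigma_n\le C\varepsilon.$$
Since $A_0\le\varepsilon L$, (3.3) gives $\sum_n\theta_n\ge1-2\varepsilon$ on $\mathcal D$. The first claim follows.

For the second claim, (2.1) gives, for a.e. $x$ and all $n\ge0$,
$$\big|\sqrt{\rho_n(x)}-\sqrt{T_n1(x)}\,|u(x)|\big|\le C2^{-n}h(x).\tag{3.7}$$
Outside $\mathcal D$ we have $Z_n\le\delta L/\varepsilon$. Hence $\sqrt{\rho_n}\le C'2^{nb}$, where $b=(N-D_1)/2<2/q$ and $C'$ denotes constants depending on $\varepsilon,\delta,M$. As in Hedberg's inequality [H], optimizing $n$ in (3.7) gives $|u|\le C'(1+h)^{b/(1+b)}$.

Now $(q+2)b/(1+b)<2$. So, outside $\mathcal D$, we have $|u|^{q+2}\le\varepsilon h^2$ where $h$ exceeds a large constant, and $|u|^{q+2}\le C'|u|^2$ elsewhere. Integration completes the proof. $\square$

The last lemma will control third derivatives of the weights and time derivatives of the coefficients.

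**Lemma 3.3.** *With $\omega_j=T_j|\nabla u|^2$, we have*
$$\sum_{n\ge1}4^n\int\theta_n|u|^2\le C\delta\,(K(u)+m),\tag{3.8}$$
$$\sum_{n\ge1}\sum_{j=0}^n2^{j-n}\int\theta_n\Big(\frac{\omega_j}{\rho_j}\Big)^{1/2}|u||\nabla u|\le CK(u).\tag{3.9}$$

*Proof.* Suppose $f\ge0$ satisfies $f(x)\le Cf(y)$ for $|x-y|\le2^{-n}$. Then $f\le CT_nf$, and so
$$\int f|u|^2\le C\int f\rho_n.\tag{3.10}$$
Put $y_n=4^n\rho_n(x)$. By (3.10) and $\theta_n\le\delta g_n$, (3.8) will follow from the pointwise bound
$$\sum_ng_ny_n\le C(h^2+|u|^2)\quad\text{a.e.}$$

Let $n_0\in[0,\infty]$ be the first index with $2^{n_0}|u(x)|>C_2h(x)$, where $C_2$ is a large constant. For $n\ge n_0$, (3.7) shows that $\rho_n(x)$ is comparable to $|u(x)|^2$. Then (3.4) gives $g_n\le C2^{-J(N-D)(n-n_0)}$. Since $J(N-D)>2$, these indices, if there are any, contribute at most $C4^{n_0}|u|^2\le C(h^2+|u|^2)$.

For $n<n_0$, (3.7) gives $y_n\le C_3h^2$. Group these indices according to the integer $i\ge0$ with $2^{-i-1}<y_n/(C_3h^2)\le2^{-i}$. If $j$ is the first index of a group, then (3.4) gives $g_n\le C4^{-J(n-j)}$ throughout that group. So the group contributes at most $C2^{-i}h^2$. Summing in $i$ proves (3.8).

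By $\theta_n\le C\sigma_n$, Young's inequality and Lemma 3.1(i), the left side of (3.9) is at most
$$C\sum_{n\ge1}\int\sigma_n|\nabla u|^2+C\sum_{j\ge0}\int\sigma_{j+1}\frac{\omega_j}{\rho_j}|u|^2.$$
By (3.2), (3.10) and Lemma 3.1(ii),
$$\int\sigma_{j+1}\frac{\omega_j}{\rho_j}|u|^2\le C\int\sigma_{j+1}\omega_j=C\int(T_j\sigma_{j+1})|\nabla u|^2\le C\int\sigma_{j+1}|\nabla u|^2.$$
Since $\sum_n\sigma_n\le C$, (3.9) follows. $\square$

## 4. Energy estimates

**Proof of Theorem 1.1(i).** Given $\varepsilon$, we choose $W$ large in terms of $\varepsilon$, and then $\delta$ small in terms of $\varepsilon$ and $W$. Let $s_n=\varepsilon2^{-n}$. For $n\ge1$ and $z\in\mathcal Z_{s_n}$ define
$$F_{n,z}(t)=\min_{a\in\mathcal A}\int s_n^2\chi_z\,(a\circ\Phi_z)|\psi(t)|^2.$$
Let $\theta_{n,z}(t)$ be the value $\theta_n(z)$ computed from $u=\psi(t)$. It is a $C^1$ function of $t$, by Lemma 2.1.

Fix a time at which (2.2) holds for all the countably many pairs $(n,z)$, and write $u=\psi(t)$. Let $\nu_{n,z}$ be the image of $\chi_z|u|^2dx$ under $\Phi_z$. Let $\phi_{n,z}$ be the weight built from the minimizer that Proposition 3.1 provides for $\nu_{n,z}$. By Lemma 3.1(iii),
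$$\theta_{n,z}=(1+O(\varepsilon))\,\theta_n(x)\quad\text{for }x\in B^z.\tag{4.1}$$

We first show that, if $n$ is good for $x\in B^z$, then
$$\Delta\phi_{n,z}(x)\ge d\,\chi_z(x)-C\varepsilon.\tag{4.2}$$
If $\chi_z(x)<\varepsilon$, this follows from Lemma 2.3 and $\Delta a\ge0$. Otherwise take $\varrho$ from (3.6), and note that $\varrho<W^{-2/D}$. For large $W$ we therefore have $\chi_z\ge\varepsilon/2$ on $B(x,\varrho2^{-n})$. The chart $\Phi_z$ maps this ball into $B_r(\Phi_z(x))$, where $r=2\varrho/\varepsilon\in[2^{-W},1]$. Since $B^z\subset B(x,2^{-n})$ and $\varrho^D\ge\varrho^k$,
$$\nu_{n,z}\big(B_r(\Phi_z(x))\big)>(\varepsilon/2)^{k+1}W^2r^k\,\nu_{n,z}(B_1).$$
For large $W$ we have $(\varepsilon/2)^{k+1}W\ge\Theta$. Now Proposition 3.1 and Lemma 2.3 give (4.2).

Combine (3.3), (4.1) and (4.2) with Lemmas 2.3 and 3.2. We obtain the pointwise bounds
$$\sum_{n,z}\theta_{n,z}|\nabla\phi_{n,z}|\le C\varepsilon,\qquad\sum_{n,z}\theta_{n,z}\nabla^2\phi_{n,z}\le(1+C\varepsilon)\mathrm{Id},\qquad\sum_{n,z}\theta_{n,z}\Delta\phi_{n,z}\ge d\,\mathbf 1_{\mathcal D}-C\varepsilon.$$
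By the Cauchy–Schwarz inequality, (3.3) and (3.8),
$$\sum_{n,z}\theta_{n,z}\int|\nabla\Delta\phi_{n,z}||u||\nabla u|\le\frac{C2^W}\varepsilon\sum_n2^n\int\theta_n|u||\nabla u|\le\frac{C2^W\sqrt\delta}\varepsilon(K+m).$$
For small $\delta$ this is at most $\varepsilon(K+m)$. Using $(V)$, (2.2) and the second part of Lemma 3.2, we conclude that
$$\frac14\sum_{n,z}\theta_{n,z}F_{n,z}''\le\sum_{n,z}\theta_{n,z}\mathcal Q_{\phi_{n,z}}(u)\le K-\frac{dq}{2(q+2)}U+C\varepsilon(H+U)+C_\varepsilon m.\tag{4.3}$$
The same estimates give
$$\sum_{n,z}\theta_{n,z}(F_{n,z}'')_+\le C(H+U+m),\qquad\sum_{n,z}\theta_{n,z}|F_{n,z}'|\le C\varepsilon\sqrt{mK}.\tag{4.4}$$

It remains to control the motion of the coefficients. Lemma 2.1 gives $|\partial_t\rho_j|\le C2^j(\rho_j\omega_j)^{1/2}$. By Lemma 3.1(iii) and (3.2),
$$|\theta_{n,z}'|\le C\theta_n(x)\sum_{j=0}^n2^j\Big(\frac{\omega_j(x)}{\rho_j(x)}\Big)^{1/2}\quad\text{for }x\in B^z.$$
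Also $|F_{n,z}'|\le C\varepsilon2^{-n}\int_{B^z}|u||\nabla u|$. Hence (3.9) yields
$$\sum_{n,z}|\theta_{n,z}'||F_{n,z}'|\le C\varepsilon K.\tag{4.5}$$

The resulting bounds on $F_{n,z}'$ and $F_{n,z}''$ hold for a.e. $t$, and they do not involve the choice of minimizers. Apply (2.3) to $F_{n,z}$ with $\zeta=\varphi^2\theta_{n,z}$, and sum over $(n,z)$. By (4.4) and (4.5), the sum and the integral may be interchanged. We obtain
$$0\le\int_I\varphi^2\Big(K-\frac{dq}{2(q+2)}U+C\varepsilon(H+U)+C_\varepsilon m\Big)dt+C\varepsilon\int_I|\varphi\varphi'|\sqrt{mK}\,dt.\tag{4.6}$$
Now use $2|\varphi\varphi'|\sqrt{mK}\le\varphi^2K+m\varphi'^2$. Multiplying the inequality by a factor $1+O(\varepsilon)$ absorbs the term $C\varepsilon U$. After renaming $\varepsilon$, this is (1.3). $\square$

**Proof of Theorem 1.1(ii).** We use the single scale $s=\varepsilon$ and one-dimensional weights, in the spirit of [Y, Z]. Let $\lambda_1>0$ be small in terms of $\varepsilon$. Put $A=\varepsilon^{-2}$, $\lambda_0=e^{-A}\lambda_1$ and $M=\varepsilon\lambda_0$.

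Fix $t$, a point $z\in\mathcal Z_s$, and a component $\xi$ of $\Phi_z$. Write $u=\psi(t)$. Let $\nu$ be the even part of the density of the image of $\chi_z|u|^2dx$ under $\xi$. It is supported in $[-1,1]$, and $\sqrt\nu\in H^1(\mathbb R)$. Let $\eta_r$ be an even mollifier supported in $[-r,r]$, $r<1$. Put $\nu_r=\eta_r*\nu$ and $f=\sqrt{\nu_r}$. The Cauchy–Schwarz inequality gives
$$\int f'^2\le\int|(\sqrt\nu)'|^2\le C\int_{B^z}(|\nabla u|^2+|u|^2).\tag{4.7}$$

For $\lambda\in[\lambda_0,\lambda_1]$, consider the problem
$$\min\Big\{\int a\nu_r+\frac\lambda2\int_{-4}^4a'^2:\ a\in C^{1,1}[-4,4]\text{ even},\ 0\le a''\le1,\ a(\pm4)=0\Big\}.\tag{4.8}$$
Let $G$ be an even function with $G''=1-\nu_r/\lambda$, and let $\hat G$ be its convex envelope on $\mathbb R$. By Taylor's formula,
$$\{G=\hat G\}=\{\nu^*\le\lambda\},\qquad\text{where}\quad\nu^*(x)=\sup_{y\in\mathbb R}\int_0^12(1-\tau)\nu_r(x+\tau y)\,d\tau\ge\nu_r(x).$$
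This set contains $\{|x|\ge4\}$, because $m\le\lambda$.

Define $a_\lambda$ by $a_\lambda'=x-\hat G'$ and $a_\lambda(\pm4)=0$. Then, a.e., $a_\lambda''=\nu_r/\lambda$ on $\{\nu^*\le\lambda\}$ and $a_\lambda''=1$ elsewhere. Also $|a_\lambda'|\le a_\lambda'(4)\le m/\lambda\le\varepsilon$. The first variation of (4.8) at $a_\lambda$ towards a competitor $a$ is
$$\lambda\int(G-\hat G)'(a'-a_\lambda')=\lambda\int(G-\hat G)(1-a'')\ge0.$$
So $a_\lambda$ is the minimizer.

Let $\bar a=A^{-1}\int_{\lambda_0}^{\lambda_1}a_\lambda\,d\lambda/\lambda$. Differentiating the resulting formula for $\bar a''$ gives, when $\nu\ne0$,
$$|\bar a'''|\le\frac{2|(\nu^*)'|+|\nu_r'|}{A\nu^*}.$$
The function $\nu^*$ is Lipschitz, and its supremum is attained at some $y$. At a point of differentiability, $(\nu^*)'(x)$ equals $\nu_r'(x)$ if $y=0$. Otherwise it equals $\frac2y\int_0^1(\nu_r(x+\tau y)-\nu_r(x))\,d\tau$. We have
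$$|f(x+\tau y)-f(x)|\le C|y|\,\mathcal Mf'(x),\qquad\int_0^1\nu_r(x+\tau y)\,d\tau\le2\nu^*(x).$$
Hence $|(\nu^*)'|\le C\sqrt{\nu^*}\,\mathcal Mf'$ a.e., and the maximal theorem gives
$$\int|\eta_r*\bar a'''|^2\nu\le\int|\bar a'''|^2\nu_r\le CA^{-2}\int f'^2.\tag{4.9}$$

Apply Lemma 2.2, with $\zeta=\varphi^2$, to the weights $s^2\chi_z(\eta_r*a)(\xi)$ and the constants $s^2\frac\lambda2\int a'^2$, where $a$ ranges over the class in (4.8). Average in $\lambda$, and sum over $z$ and over the $N$ components $\xi$. For each $z$ we obtain the weight
$$\phi_z=s^2\chi_z\sum_\xi(\eta_r*\bar a_\xi)(\xi),$$
to which the estimates of Lemma 2.3 apply. By (4.7) and (4.9), the terms containing $\nabla\Delta\phi_z$ add up to at most
$$C\varepsilon^{-1}\big(\sqrt{mK}+A^{-1}(K+m)\big)\le C\varepsilon K+C_\varepsilon m,$$
uniformly in $r$.

Since $\nu$ is continuous, $\eta_r*\bar a''\to1$ on $\{\nu>\lambda_1\}$ as $r\to0$. On the other level sets of $\xi$ we use the Gagliardo–Nirenberg inequality
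$$\int|v|^{q+2}\le C\Big(\int|v|^2\Big)^{q/2}\int|\nabla v|^2,$$
which holds in $\mathbb R^{N-1}$ and in half-spaces because $q=4/(N-1)$. With $v=\sqrt{\chi_z}\,u$ it gives
$$\int_{\{\nu(\xi)\le\lambda_1,\ \chi_z\ge\varepsilon\}}|u|^{q+2}\le C(\varepsilon)\lambda_1^{q/2}\int_{B^z}(|\nabla u|^2+|u|^2).$$
Choose $\lambda_1$ so that $C(\varepsilon)\lambda_1^{q/2}\le\varepsilon$. The regions where $\chi_z<\varepsilon$ cost at most $C\varepsilon U$ in total. Letting $r\to0$ and using Fatou's lemma, we obtain (4.6) with $d=N$. We conclude as before. $\square$

**Proof of Theorem 1.2.** Take $d=\lceil4/q\rceil$ in case (a) and $d=N$ in case (b). In both cases $dq>4$. Since $U/(q+2)=H/2-E$ and $K\le H$, (1.3) gives
$$\int_I\varphi^2\Big[\Big(\frac{dq}4-1-\varepsilon\Big)H(\psi)-\frac{dq}2E-C_\varepsilon m\Big]dt\le\varepsilon m\int_I\varphi'^2dt.\tag{4.10}$$
Choosing $\varepsilon=(dq-4)/8$ proves (1.4), with $C_0=4dq/(dq-4)$. $\square$

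## 5. Blow-up analysis

We use the fact that the infimum of $\int\varphi'^2/\int\varphi^2$ is $\pi^2/|I|^2$. It is zero when $I$ is unbounded.

**Proof of Corollary 1.1.** Part (i) follows from this fact, since the left side of (1.4) is nonnegative. For (ii), take $\varphi=1$ on $[t-h,t+h]$, $\varphi=0$ outside $[t-2h,t+2h]$, and $\varphi$ affine in between. Then $\int\varphi^2\le4h$ and $\int\varphi'^2=2/h$. $\square$

**Proof of Corollary 1.2.** The bound follows from (1.4), applied to $e^{-i\mu t}u$ on $I=\mathbb R$.

If $(N-2)q<4$, every solution $u\in\mathcal H$ of (1.2) is bounded by elliptic regularity, so it lies in $L^{2q+2}$. Solutions with $E\le c$ are therefore bounded in $\mathcal H$, and their multipliers $\mu=(H(u)-U(u))/m$ are bounded. The space $\mathcal H$ embeds compactly into $L^2\cap L^{q+2}$, and
$$u=(-\Delta+V+1)^{-1}\big((\mu+1)u+|u|^qu\big).$$
Thus every sequence of such solutions has a subsequence that converges in $\mathcal H$ to a solution. The last assertion follows by minimizing $E$ on this compact set. $\square$

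**Proof of Corollary 1.3.** If $K=\tau_m^2$ at some time, then $E\ge c_m$, which is excluded. By continuity, either $K<\tau_m^2$ on $I$ or $K>\tau_m^2$ on $I$.

In the second case, use (4.10) with $d=N$ and $\varepsilon=\eta(\beta-1)/2$. Theorem 1.1 permits this for small $m$. Since $H>\tau_m^2$ and $2\beta E\le(1-\eta)(\beta-1)\tau_m^2$, the bracket in (4.10) is at least $\varepsilon\tau_m^2-C_\varepsilon m$. As $m\to0$ we have $\kappa_m\to0$ and $\tau_m\to\infty$. So the bracket is at least $\varepsilon\tau_m^2/2$ for small $m$. This gives $\tau_m^2/2\le\pi^2m/|I|^2$. $\square$

**Proof of Theorem 1.3.** Let $d=\lceil4/q\rceil$. Since $(d-2)q<4$, the equation $-\Delta Q+Q=Q^{q+1}$ has a positive, exponentially decaying ground state $Q$ in $\mathbb R^d$. A Dirichlet solution on $(0,1)^d$ extends to a solution on $(\mathbb R/2\mathbb Z)^N$: reflect it oddly, and make it constant in the remaining variables. This multiplies $m$, $K$, $U$ and $E$ by $2^N$. It therefore suffices to work on the cube.

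Suppose first that $q=4/d$. We use the concentration mechanism of [GS]. Let $m_*=\int Q^2$. By [W],
$$E\ge\tfrac12\big(1-(m/m_*)^{2/d}\big)K.$$
Hence, for $m<m_*$, there is a minimizer $u_m\in H_0^1((0,1)^d)$ of $E$ at mass $m$, and $E(u_m)\ge0$. Truncated and concentrated copies of $Q$ give functions of mass $m_*$ with arbitrarily small energy. Multiplying them by $\sqrt{m/m_*}$ shows that $E(u_m)\to0$ as $m\uparrow m_*$.

If $K(u_m)$ stayed bounded along a sequence, a weak limit would have mass $m_*$ and energy at most $0$. Its extension by zero would be an optimizer of the Gagliardo–Nirenberg inequality in $\mathbb R^d$. This is impossible, since optimizers vanish nowhere. Thus $K(u_m)\to\infty$.

For general $q\ge4/N$, let $w_R$ be a positive least action solution of $-\Delta w+w=w^{q+1}$ in $H_0^1((0,R)^d)$. As $R\to\infty$, these functions form a minimizing family for the corresponding problem in $\mathbb R^d$. By concentration compactness [L], a subsequence converges in $H^1(\mathbb R^d)$ to a ground state, after translations. The Pohozaev identity then gives
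$$\frac{K(w_R)}{U(w_R)}\to\frac{dq}{2(q+2)}.$$
The standing waves $R^{2/q}w_R(Rx)$ on the unit cube have the same ratio. Their masses are $O(R^{4/q-d})=O(1)$, while $K\to\infty$. Hence, for small $\varepsilon$, they violate (1.3) with any real number larger than $d$ in place of $d$. $\square$
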